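\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem*{clm}{Claim}

\newcommand{\CA}{\mathcal A}
\newcommand{\CM}{\mathcal M}
\newcommand{\FC}{\mathfrak C}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\autf}{Autf}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cl}{cl}

\title[The structure of tame flows]{On the structure of tame flows and Newelski's conjecture without amenability}
\author{Claude}
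\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for tame flows of arbitrary groups, assuming neither metrizability nor the existence of an invariant measure. A minimal left ideal of the Ellis semigroup is an irreducible extension of a compact group extension of a strongly proximal flow, and the compact group is the Ellis group. Consequently, the Ellis group of every tame flow is the generalized Bohr compactification below its Ellis semigroup. This is a form of Newelski's conjecture which holds without amenability. We also prove compact domination in generic fibers, and we extend Glasner's structure theorem to all tame minimal flows, with a conclusion that is stronger even in the metrizable case. The proof uses neither Glasner's theorem nor the Hausdorffness of the Ellis group, and it yields both.

In model theory, these results identify the Ellis group of every NIP group with its externally definable generalized Bohr compactification. Finally, we prove the conjecture of Hoffmann and Krupi\'nski that the Bohr compactification below the Ellis flow of a NIP theory is its Kim--Pillay Galois group.
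\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a discrete group. By a \emph{flow} we mean an action of $G$ by homeomorphisms on a nonempty compact Hausdorff space $X$. An \emph{ambit} has, in addition, a chosen point whose orbit is dense. The pointwise closure of the image of $G$ in $X^X$ is the \emph{Ellis semigroup} $E(X,G)$. If $\CM$ is one of its minimal left ideals and $u\in\CM$ is an idempotent, then $u\CM$ is a group, called the \emph{Ellis group}. It carries the $\tau$-topology. We study flows which are \emph{tame}, a dynamical form of the model-theoretic property NIP. The remaining definitions are collected in Section~\ref{sec:prelim}.

\subsection{Motivation}
We address three related problems.

The first is to identify the Ellis group. Newelski \cite{New} proposed that for a well-behaved definable group it is the definable Bohr compactification. Chernikov and Simon \cite{CS} proved this for definably amenable NIP groups. Hoffmann and Krupi\'nski \cite{HK} proved an abstract version, the \emph{Generalized Newelski's Conjecture} (GNC): if $E(X,G)$ is tame and amenable, then $u\CM$ is the Bohr compactification of $G$ below $E(X,G)$. Without amenability this fails already for $\mathrm{SL}_2(\mathbb R)$ \cite{GPP}. For a general tame flow, $u\CM$ was known to be Hausdorff. This was deduced from Glasner's structure theorem in the metrizable case \cite{CGK}, and then obtained in general by forcing \cite{BZ}.

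A natural replacement for the Bohr compactification is the \emph{generalized Bohr compactification}, that is, the compact group of the universal group extension of the universal minimal proximal flow. Below the universal ambit it is the largest Hausdorff quotient of $u\CM$ \cite[Theorem IX.4.2]{Gl76}. The same was asserted for externally definable flows in \cite[Theorem 2.5]{KP}, but Zucker found a gap in that proof. The description of these objects below a given ambit is posed as a problem in \cite[Subsection 3.3]{HK}.

The second problem is to describe tame minimal flows. For abelian $G$ this was done by Huang \cite{Hu}, Kerr and Li \cite{KL}, and Glasner \cite{Gl07}; the paper \cite{KL} covers nonmetrizable flows. For general $G$, Glasner's structure theorem \cite{Gl18} requires metrizability. In the nonmetrizable amenable case, \cite{HK1,HK} show that the flow is uniquely ergodic and that the map onto its maximal equicontinuous factor is proximal and a measure-theoretic isomorphism. A project of Hoffmann and Zucker on removing metrizability from \cite{Gl18} is announced in \cite{HK}; we have not seen it.

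The third problem is the conjecture of \cite{HK} that, for a NIP theory, passing from the space of types to its Ellis semigroup does not enlarge the Bohr compactification.

\subsection{Main results in abstract topological dynamics}
Let $(\CA,a_0,G)$ be a tame ambit with a left continuous semigroup operation extending the action of $G$. Equivalently, $\CA$ is the Ellis semigroup of a tame flow. Fix a minimal left ideal $\CM$ of $\CA$ and an idempotent $u\in\CM$, and let $K:=u\CM$ with the $\tau$-topology. A factor map is \emph{irreducible} (or \emph{highly proximal}) if every nonempty open subset of its domain contains a whole fiber.

\begin{theorem}\label{thm:main}
The group $K$ is a compact Hausdorff topological group, and there are factor maps
$$\CM\xrightarrow{\ \rho\ }Z\xrightarrow{\ \sigma\ }Y$$
with the following properties.
\begin{enumerate}
\item The map $\rho$ is irreducible.
\item The formula $\rho(p)\cdot k:=\rho(pk)$ defines a free, jointly continuous action of $K$ on $Z$ by flow automorphisms, and $\sigma$ is the quotient map onto $Y=Z/K$.
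\item The flow $Y$ is strongly proximal. It is trivial if and only if $\CA$ is amenable.
\item The flow $Y$ is the universal minimal proximal flow below $\CA$, and $Z$ is the universal compactification flow below $\CA$.
\end{enumerate}
In particular, the Ellis group $K$ is the generalized Bohr compactification of $G$ below $\CA$.
\end{theorem}

The case of trivial $Y$ is the GNC (Corollary~\ref{cor:GNC}). The next theorem is a measure-theoretic counterpart of (1). Let $\fh$ be the Haar probability measure on $K$. For $y\in Y$, let $\fh_y$ be its image under $k\mapsto zk$, where $z$ is any point of $\sigma^{-1}(y)$.

\begin{theorem}[Compact domination]\label{thm:domination}
For every $f\in C(\CM)$ there is a dense $G_\delta$ set $Y_f\subseteq Y$ such that, for each $y\in Y_f$, the function $f$ is constant on $\rho^{-1}(z)$ for $\fh_y$-almost every $z$.
\end{theorem}

Both theorems descend to arbitrary tame minimal flows.

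\begin{theorem}\label{thm:minimal}
Let $(X,G)$ be a tame minimal flow and take $\CA:=E(X,G)$. There are a closed subgroup $H\leqslant K$, a tame minimal flow $\widetilde X\subseteq X\times Y$, and factor maps
$$X\xleftarrow{\ \eta\ }\widetilde X\xrightarrow{\ \iota\ }Z/H\longrightarrow Y$$
such that $\eta$ is strongly proximal, $\iota$ is irreducible, and Theorem~\ref{thm:domination} holds for $\iota$ in place of $\rho$, with the images of the measures $\fh_y$ in $Z/H$.

If $X$ is metrizable, then so are $\widetilde X$, $Z$, $Y$ and $K$. In that case $\iota$ is almost one-to-one, and for all $y$ in a dense $G_\delta$ subset of $Y$, almost every point of $Z/H$ above $y$ has exactly one preimage under $\iota$.
\end{theorem}

In \cite{Gl18}, a diagram of this shape is obtained for metrizable $X$ when the map $\widetilde X\to Y$ is open. In general, both $\widetilde X$ and $Y$ are first replaced there by auxiliary almost one-to-one extensions. Theorem~\ref{thm:minimal} needs no such replacement, and all flows in its diagram are tame.

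\begin{cor}\label{cor:amenable}
Let $(X,G)$ be a tame minimal flow with an invariant probability measure. Then $Y$ is trivial, and $\iota\colon X\to K/H$ is the maximal equicontinuous factor. This map is irreducible, and every $f\in C(X)$ is constant on Haar-almost every fiber.
\end{cor}

Let us describe the method and its sources. In \cite{CGK,HK1}, Hausdorffness of $K$ is the starting point, and Haar measure is transferred from $K$ to $\CM$. We go in the opposite direction. A minimal closed convex invariant set of measures, a device also used in \cite{Gl18}, supplies a measure $\lambda$ on $\CM$ which is fixed by $K$. We let $Z$ be the set of operators $f\mapsto f\circ p$ from $C(\CM)$ to $L^2(\lambda)$, for $p\in\CM$. The group $K$ acts on $Z$ through a compact group of orthogonal operators. For $G$-invariant $\lambda$, this compact group appears in \cite[Lemma 5.1]{HK}. The main step is Proposition~\ref{prop:irreducible}, which builds an independent sequence from any failure of irreducibility. The perturbation argument in the proof of Theorem~\ref{thm:domination} is a relative version of the one used by Fuhrmann, Glasner, J\"ager and Oertel \cite{FGJO} for almost automorphic flows; see also \cite{FK,Si}.

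\subsection{Results in model-theoretic contexts}
For a group $G$ definable in a NIP structure $M$, the theorems above apply to the ambit $S_{G,\mathrm{ext}}(M)$ of external types. So the Ellis group is the externally definable generalized Bohr compactification of $G$, which establishes under NIP the identification asserted in \cite[Theorem 2.5]{KP}. We also get a form of generic compact domination for all NIP groups (Corollary~\ref{cor:groups}). For definably amenable groups this is due to Chernikov and Simon \cite{CS} in the sense of category, and to Simon \cite{Si} in the sense of measure.

Now let $\FC$ be a monster model of a complete theory $T$, enumerated by $\bar c$. Let $S_{\bar c}(\FC)$ be the space of global extensions of $\tp(\bar c/\emptyset)$. Our last result proves the conjecture mentioned above (see also \cite[Question 6.15]{HK}).

\begin{theorem}\label{thm:theories}
If $T$ has NIP, then the Bohr compactifications of $\aut(\FC)$ below $S_{\bar c}(\FC)$ and below $E(S_{\bar c}(\FC),\aut(\FC))$ coincide. Both are the quotient map $\aut(\FC)\to\gal_{KP}(T)$.
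\end{theorem}

The analogue for definable groups is due to Chernikov, Pillay and Simon \cite{CPS}.

\section{Preliminaries}\label{sec:prelim}

We write $C(X)$ for the algebra of real continuous functions on $X$, and $\Prob(X)$ for the space of regular Borel probability measures with the weak-$*$ topology. Measurability refers to the completed measure, and $L^2$-spaces are real.

\subsection{Flows and extensions}
A flow is \emph{amenable} if it carries an invariant probability measure. Two points are \emph{proximal} if some element of the Ellis semigroup identifies them, and a flow is \emph{proximal} if all pairs are. A factor map is \emph{strongly proximal} if the orbit closure of every probability measure supported in one fiber contains a point mass. A flow is strongly proximal if its map onto the trivial flow is.

A factor map is irreducible exactly when no proper closed subset of its domain is mapped onto the target. For metrizable flows, the Baire category theorem shows that an irreducible map is \emph{almost one-to-one}: the points with a single preimage are dense. We will often use that a minimal flow is covered by finitely many translates of any nonempty open set.

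A \emph{compactification flow} is a minimal flow $Z'$ with a faithful, jointly continuous right action of a compact Hausdorff group $K'$ by automorphisms, such that $Z'/K'$ is proximal. This action is free, because an automorphism of a minimal flow which fixes a point is the identity. A minimal flow is \emph{below $\CA$} if it is a factor of $\CA$. A proximal minimal flow (respectively, a compactification flow) below $\CA$ is \emph{universal} if all others are its factors. These universal flows are unique up to isomorphism, and the compact group of the universal compactification flow is the \emph{generalized Bohr compactification of $G$ below $\CA$} \cite[Subsection 3.3]{HK}.

\subsection{Ellis semigroups and tameness}
A sequence $(f_n)$ of real functions on a set is \emph{independent} if there are $a<b$ such that, for all disjoint finite sets $I,J$ of indices, some point $x$ satisfies $f_n(x)<a$ for $n\in I$ and $f_n(x)>b$ for $n\in J$. A flow $X$ is \emph{tame} if, for every $f\in C(X)$, the set $\{f\circ g:g\in G\}$ contains no independent sequence.

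\begin{fact}\label{fact:tame}
\begin{enumerate}
\item \textup{\cite{Ro}} A uniformly bounded sequence of real functions has a pointwise convergent subsequence or an independent subsequence.
\item \textup{\cite[Lemma 5.4]{GM}} Subflows, products and factors of tame flows are tame. In particular, $E(X,G)$ is tame whenever $X$ is.
\end{enumerate}
\end{fact}

Until the end of Section~\ref{sec:more}, we keep $\CA$, $\CM$, $u$ and $K$ as in the introduction. We write $g$ for $ga_0\in\CA$. Recall that $pu=p$ for all $p\in\CM$, and that right multiplication by an element of $K$ is an automorphism of the minimal flow $\CM$. For $A\subseteq K$, let $u\circ A$ consist of the limits of convergent nets $(g_ia_i)$ with $a_i\in A$, $g_i\in G$ and $g_i\to u$. The closure operator of the $\tau$-topology is
$$\cl_\tau(A)=K\cap(u\circ A)=u(u\circ A);$$
see \cite[Chapter IX]{Gl76} and \cite[Subsection 2.2]{HK}.

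Call a flow $W$ an \emph{$\CA$-flow} if, for each $w\in W$, the map $g\mapsto gw$ extends to a continuous map $p\mapsto pw$ on $\CA$. By density of $G$, this is a semigroup action, $\CA w=\overline{Gw}$, and continuous $G$-maps between $\CA$-flows commute with it. The class of $\CA$-flows contains $\CA$ and is closed under subflows, products and factors.

\begin{remark}\label{rem:proximal}
In an $\CA$-flow, proximal points $w_1,w_2$ which are fixed by $u$ are equal. Indeed, $pw_1=pw_2$ gives $(upu)w_1=(upu)w_2$, and $upu$ is invertible in $K$.
\end{remark}

\subsection{Measures and operators}
The next lemma is a special case of results of Bourgain, Fremlin and Talagrand \cite{BFT,Ta}. We include a proof, since we need it for nonmetrizable spaces.

\begin{lemma}\label{lem:BFT}
Let $W$ be a tame $\CA$-flow, $f\in C(W)$ and $\mu\in\Prob(W)$. Then $f\circ p$ is $\mu$-measurable for every $p\in\CA$, and the map $p\mapsto f\circ p$ from $\CA$ to $L^2(\mu)$ is continuous.
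\end{lemma}

\begin{proof}
By Fact~\ref{fact:tame}(1) and dominated convergence, $\{f\circ g:g\in G\}$ is relatively compact in $L^2(\mu)$. So $g\mapsto f\circ g$ extends continuously to $\beta G$. Let $\mathcal U\in\beta G$ have image $p$ in $\CA$, and let $h$ be a Borel representative of the $L^2$-limit of $f\circ g$ along $\mathcal U$. Since $\beta G\to\CA$ is a quotient map, it suffices to show that $h=f\circ p$ almost everywhere.

Suppose not. After possibly replacing $f$ by $-f$, there are $a<b$ such that $A:=\{f\circ p<a\}\cap\{h>b\}$ has positive outer measure. Choose a Borel set $A^*$ with $A\subseteq A^*\subseteq\{h>b\}$ such that all measurable subsets of $A^*\setminus A$ are null. Choose a compact subset of $A^*$ of positive measure, and let $S$ be the support of the restriction of $\mu$ to it. Every nonempty relatively open $O\subseteq S$ has positive measure, so it meets $A$. Hence, for $\mathcal U$-almost all $g$, we have $f\circ g<a$ somewhere on $O$. Also $\int_O h\,d\mu>b\mu(O)$, so for $\mathcal U$-almost all $g$ we have $f\circ g>b$ somewhere on $O$. One $g$ works for any finitely many such sets $O$. Starting from $S$ and splitting repeatedly, we obtain an independent sequence $(f\circ g_n)$, a contradiction.
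\end{proof}

\begin{lemma}\label{lem:operators}
Let $W$ be a tame $\CA$-flow and $\mu\in\Prob(W)$.
\begin{enumerate}
\item $\Prob(W)$ is an $\CA$-flow, with the affine action given by $\int f\,d(p\mu)=\int f\circ p\,d\mu$.
\item If $p\mu=\mu$, then $f\mapsto f\circ p$ extends from $C(W)$ to a linear isometry $U_p$ of $L^2(\mu)$. Moreover, $U_p(f\circ q)=f\circ(qp)$ for all $f\in C(W)$ and $q\in\CA$.
\item If $p$ and $q$ fix $\mu$, then $U_{qp}=U_pU_q$. If $p$ is also an idempotent, then $U_p=I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma~\ref{lem:BFT} and the Riesz representation theorem. For (2), note that $\|f\circ p\|_2^2=\int f^2\,d(p\mu)=\|f\|_2^2$ and that $C(W)$ is dense in $L^2(\mu)$. The identity holds by definition when $q\in G$, and both sides are continuous in $q$ by Lemma~\ref{lem:BFT}. Item (3) follows from (2), since an idempotent isometry is the identity.
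\end{proof}

\section{Newelski's conjecture without amenability}

\subsection{Construction of the group extension}

\begin{lemma}\label{lem:lambda}
There is $\lambda\in\Prob(\CM)$ with $k\lambda=\lambda$ for all $k\in K$. The set $P:=\{p\in\CM:p\lambda=\lambda\}$ is a closed subsemigroup containing $K$, and $\lambda(P)=1$.
\end{lemma}

\begin{proof}
Let $Q$ be minimal among the nonempty closed convex $G$-invariant subsets of $\Prob(\CM)$. Take $\nu_1,\nu_2\in Q$ with midpoint $\nu$. The closed convex hull of the compact set $\CA\nu$ is $Q$. By Milman's theorem, some $p\nu$ is an extreme point of $Q$, and then $p\nu_1=p\nu_2$. So $Q$ is proximal, and by Remark~\ref{rem:proximal}, $uQ$ is a singleton $\{\lambda\}$. As $K\lambda\subseteq uQ$, the measure $\lambda$ is fixed by $K$.

The map $\pi_0\colon\CM\to Q$ given by $\pi_0(q):=q\lambda$ is continuous, so the subsemigroup $P$ is closed. Since $\pi_0(uq)=\lambda$ for all $q\in\CM$, every $F\in C(Q)$ satisfies
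$$\int F\circ\pi_0\,d\lambda=\int F\circ\pi_0\,d(u\lambda)=\int F(\pi_0(uq))\,d\lambda(q)=F(\lambda).$$
Thus $(\pi_0)_*\lambda$ is the point mass at $\lambda$, that is, $\lambda(P)=1$.
\end{proof}

Fix this $\lambda$, and consider the isometries $U_q$ of $L^2(\lambda)$ for $q\in P$. By Lemma~\ref{lem:operators}(3), $U_u=I$ and $U_q=U_{uq}$. Hence
$$\Lambda:=\{U_q:q\in P\}=\{U_k:k\in K\}$$
is a group of orthogonal operators. With the strong operator topology it is a Hausdorff topological group. Define $\kappa\colon P\to\Lambda$ by $\kappa(q):=U_q^{-1}$.

For $p\in\CM$, define
$$\rho(p)\colon C(\CM)\to L^2(\lambda),\qquad \rho(p)(f):=f\circ p.$$
Let $Z:=\rho[\CM]$, with the topology of pointwise norm convergence, and let $z_0:=\rho(u)$. Since $U_u=I$, the operator $z_0$ sends each function to its own class in $L^2(\lambda)$. For $g\in G$ and $l\in\Lambda$, put
$$(gz)(f):=z(f\circ g),\qquad (zl)(f):=l^{-1}(z(f)).$$

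\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item The group $\Lambda$ is compact, $\kappa$ is a continuous homomorphism with $\kappa[K]=\Lambda$, and $\kappa_*\lambda$ is the Haar measure of $\Lambda$.
\item The map $\rho\colon\CM\to Z$ is a factor map. For $p\in\CM$ and $q\in P$,
$$\rho(pq)=\rho(p)\kappa(q)\qquad\text{and}\qquad\rho(q)=z_0\kappa(q).$$
\item The group $\Lambda$ acts on $Z$ freely, jointly continuously and by flow automorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:BFT} and density of $C(\CM)$, the map $q\mapsto U_q$ is strongly continuous on the compact set $P$. So $\Lambda$ is compact and $\kappa$ is continuous. It is a homomorphism by Lemma~\ref{lem:operators}(3). Given $\psi\in C(\Lambda)$, extend $\psi\circ\kappa$ to some $f\in C(\CM)$. For $k\in K$,
$$\int_P\psi(\kappa(k)\kappa(q))\,d\lambda(q)=\int f\,d(k\lambda)=\int_P\psi(\kappa(q))\,d\lambda(q).$$
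So $\kappa_*\lambda$ is left invariant.

(2) Continuity is Lemma~\ref{lem:BFT}, and equivariance is immediate. The two identities are Lemma~\ref{lem:operators}(2) and the definition of $U_q$.

(3) By (2), $\Lambda$ preserves $Z$. Its action is jointly continuous and commutes with $G$ by the defining formulas. If $l$ fixes a point, then it fixes $z_0$, as $Z$ is minimal. The range of $z_0$ is dense in $L^2(\lambda)$, so $l=I$.
\end{proof}

\subsection{Irreducibility}

\begin{proposition}\label{prop:irreducible}
The map $\rho$ is irreducible.
\end{proposition}

\begin{proof}
Suppose that $\rho[D]=Z$ for a proper closed set $D\subseteq\CM$. Choose $f\in C(\CM)$ which equals $1$ on $D$ and vanishes somewhere. Put $A_0:=\{f<1/3\}$ and $A_1:=\{f>2/3\}$. Then $\rho[A_1]=Z$. Finitely many translates of $\rho[A_0]$ cover $Z$, so its closure has nonempty interior. Hence there are a nonempty open set $W\subseteq Z$ and an open neighborhood $V$ of the identity in $\Lambda$ such that
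$$WV\subseteq\overline{\rho[A_0]}\cap\overline{\rho[A_1]}.$$

\begin{clm}
Let $C\subseteq\kappa^{-1}[V]$ be a Borel set with $\lambda(C)>0$, and let $i\in\{0,1\}$. There is a dense open subset $O$ of $W$ such that $\lambda(C\cap g^{-1}A_i)>0$ whenever $gz_0\in O$.
\end{clm}

\begin{proof}[Proof of the claim]
Choose a nonnegative $f_i\in C(\CM)$ with $A_i=\{f_i>0\}$, and let
$$O:=\Big\{z\in W:\int_C z(f_i)\,d\lambda>0\Big\}.$$
This set is open by the definition of the topology on $Z$. We have $(gz_0)(f_i)=f_i\circ g$. So a point $gz_0\in W$ belongs to $O$ if and only if $\lambda(C\cap g^{-1}A_i)>0$.

To prove density, let $W'\subseteq W$ be nonempty and open. Pick $l\in V$ in the support of $\kappa_*(\lambda|_C)$. The open set $W'l$ is contained in $\overline{\rho[A_i]}$, so it contains $\rho(p)$ for some $p\in A_i$. Choose open sets $N\ni\rho(p)$ and $V'\ni l$ with $N(V')^{-1}\subseteq W'$. The set $C':=C\cap\kappa^{-1}[V']$ has positive measure, and finitely many translates of $A_i\cap\rho^{-1}[N]$ cover $\CM$. So, for some $g\in G$, the set
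$$\{q\in C':gq\in A_i\cap\rho^{-1}[N]\}$$
has positive measure. For any $q$ in this set, Lemma~\ref{lem:Z}(2) gives
$$gz_0=\rho(gq)\kappa(q)^{-1}\in N(V')^{-1}\subseteq W'.$$
Therefore $gz_0\in O\cap W'$.
\end{proof}

We now choose $g_1,g_2,\ldots\in G$ such that, for every $n$ and every $s\in\{0,1\}^n$, the set
$$C_s:=\kappa^{-1}[V]\cap\bigcap_{j\leqslant n}g_j^{-1}A_{s(j)}$$
has positive measure. For $n=0$ this holds because $\kappa_*\lambda$ is Haar measure. Given $g_1,\ldots,g_n$, apply the claim to all pairs $(C_s,i)$. The resulting finitely many dense open subsets of $W$ have a nonempty open intersection, and we choose $g_{n+1}$ with $g_{n+1}z_0$ in it. The sequence $(f\circ g_n)$ is independent, which contradicts tameness of $\CM$.
\end{proof}

\begin{cor}\label{cor:K}
The map $\kappa|_K\colon(K,\tau)\to\Lambda$ is a group isomorphism and a homeomorphism.
\end{cor}

\begin{proof}
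Suppose that $k\ne u$ and $\kappa(k)=I$. Choose an open neighborhood $A$ of $u$ in $\CM$ with $Ak\cap A=\emptyset$. Since $\rho(pk)=\rho(p)$ for all $p$, the set $A$ contains no fiber of $\rho$. This contradicts Proposition~\ref{prop:irreducible}. So $\kappa|_K$ is bijective.

It remains to show that $\kappa[\cl_\tau(A)]=\overline{\kappa[A]}$ for every $A\subseteq K$. Consider nets $g_i\to u$ and $a_i\in A$ such that $g_ia_i\to q\in\CM$ and $\kappa(a_i)\to l\in\Lambda$. By compactness, every $q\in u\circ A$ and every $l\in\overline{\kappa[A]}$ occurs in this way. We have
$$\rho(q)=\lim_i\,(g_iz_0)\kappa(a_i)=z_0l.$$
Hence $z_0\kappa(uq)=\rho(uq)=(uz_0)l=z_0l$, and so $\kappa(uq)=l$. Since $\cl_\tau(A)=u(u\circ A)$, the required equality follows.
\end{proof}

From now on, we identify $\Lambda$ with $K$. Then $\kappa(q)=uq$ for $q\in P$, and $\rho$ is injective on $K$. Let $Y:=Z/K$, let $\sigma\colon Z\to Y$ be the quotient map, and put $y_0:=\sigma(z_0)$. For $p\in\CM$ we have $u\rho(p)=\rho(up)\in z_0K$, so
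\begin{equation}\label{eq:uY}
uY=\{y_0\}.
\end{equation}

\subsection{Universality}

\begin{lemma}\label{lem:factor}
Let $f\in C(\CM)$, and assume that $k\mapsto f(pk)$ is $\tau$-continuous on $K$ for every $p\in\CM$. Then $f$ is constant on each fiber of $\rho$.
\end{lemma}

\begin{proof}
If $\rho(p)=\rho(p')$, then $f(pq)=f(p'q)$ for $\lambda$-almost all $q\in P$. Here $pq=p\kappa(q)$ and $p'q=p'\kappa(q)$. So the open set $\{k\in K:f(pk)\ne f(p'k)\}$ is Haar null, and hence empty. Taking $k=u$ gives $f(p)=f(p')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertion about $K$ and items (1) and (2) have been proved.

(3) By \eqref{eq:uY} and Lemma~\ref{lem:operators}(1), $u\nu=\delta_{y_0}$ for all $\nu\in\Prob(Y)$. So $Y$ is strongly proximal. If $\CA$ is amenable, then so is its factor $Y$. The invariant measure must be $\delta_{y_0}$, and $Y$ is trivial by minimality. Conversely, suppose that $Y$ is trivial. For each $g\in G$ there is $k\in K$ with $\rho(gu)=\rho(k)$. The operator $\rho(p)$ determines the measure $p\lambda$, so $g\lambda=gu\lambda=k\lambda=\lambda$. Thus $\CA$ is amenable.

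(4) By (2) and (3), $Z$ is a compactification flow. Let $Z'$ be any compactification flow below $\CA$, with group $K'$. Choose $z'\in uZ'$, and define a factor map $\chi\colon\CM\to Z'$ by $\chi(p):=pz'$. For $k\in K$, the points $kz'$ and $z'$ have the same image in $Z'/K'$, by Remark~\ref{rem:proximal}. So there is a unique $\theta(k)\in K'$ with $kz'=z'\theta(k)$, and
$$\chi(pk)=\chi(p)\theta(k)\qquad(p\in\CM).$$

The map $\theta$ is $\tau$-continuous. Indeed, let $k\in\cl_\tau(A)$, witnessed by $g_i\to u$ and $g_ia_i\to k$. Passing to a subnet, assume that $\theta(a_i)\to l$. Then $kz'=\lim_i(g_iz')\theta(a_i)=z'l$, so $\theta(k)=l\in\overline{\theta[A]}$.

Lemma~\ref{lem:factor} now applies to $F\circ\chi$ for every $F\in C(Z')$. Hence $\chi$ factors through $\rho$, and $Z'$ is a factor of $Z$. If $Z'$ is proximal, we may take $K'$ trivial. Then $\chi$ is $K$-invariant and factors through $Y$.
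\end{proof}

We recover \cite[Theorem 4.4]{HK}. Let $B$ be the Bohr compactification of $G$ below $\CA$, that is, the largest group compactification of $G$ which is a factor of the ambit $\CA$. Newelski's map $\widehat\theta\colon K\to B$ is the continuous epimorphism $k\mapsto ke_B$ \cite[Corollary 3.19]{HK}.

\begin{cor}\label{cor:GNC}
If $\CA$ is amenable, then $\widehat\theta$ is an isomorphism of topological groups.
\end{cor}

\begin{proof}
Here $Z=z_0K$. The equation $gz_0=z_0b(g)$ defines a homomorphism $b\colon G\to K$ with dense image, and this compactification is below $\CA$. So there is a map of ambits $(B,e_B)\to(Z,z_0)$. It sends $ke_B$ to $kz_0=z_0k$. Hence $\widehat\theta$ is injective.
\end{proof}

\section{More on the structure of tame flows}\label{sec:more}

\subsection{Compact domination}

\begin{proof}[Proof of Theorem~\ref{thm:domination}]
Fix rationals $a<b$, and put $A_0:=\{f<a\}$ and $A_1:=\{f>b\}$. The sets $O_i:=\{z\in Z:\rho^{-1}(z)\subseteq A_i\}$ are open, and irreducibility gives $\rho[A_i]\subseteq\overline{O_i}$. Let $D:=\overline{O_0}\cap\overline{O_1}$. If $f$ is not constant on $\rho^{-1}(z)$, then $z\in D$ for some choice of $a,b$.

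The function $y\mapsto\fh_y(D)$ is upper semicontinuous, so its continuity points form a dense $G_\delta$ set. There are countably many pairs $a,b$. It therefore suffices to prove that this function vanishes at each continuity point.

For $z\in Z$, write $D_z:=\{k\in K:zk\in D\}$. Suppose that $\sigma(z_*)$ is a continuity point and $\fh(D_{z_*})>0$. Every open set containing $D_{z_*}$ also contains $D_z$ for all $z$ close to $z_*$. Moreover, $\fh(D_z)\to\fh(D_{z_*})$ as $z\to z_*$. By outer regularity,
\begin{equation}\label{eq:L1}
\fh(D_z\,\triangle\,D_{z_*})\longrightarrow0\qquad\text{as }z\to z_*.
\end{equation}

\begin{clm}
Let $W\subseteq Z$ be nonempty and open, and let $V$ be a neighborhood of the identity in $K$. There is $z\in W$ such that $zkV$ meets both $O_0$ and $O_1$ for every $k\in D_z$.
\end{clm}

\begin{proof}[Proof of the claim]
Cover $K$ by finitely many open sets $V_j$ with $V_j^{-1}V_j\subseteq V$. Put $I(z):=\{(i,j):zV_j\cap O_i\ne\emptyset\}$, and choose $z\in W$ with $|I(z)|$ maximal. Each condition $(i,j)\in I(z)$ is open in $z$, so $I$ is constant on an open neighborhood $W'\subseteq W$ of $z$. Let $k\in D_z\cap V_j$ and $i\in\{0,1\}$. The neighborhood $W'k$ of $zk$ meets $O_i$, so $(i,j)\in I(z)$. Since $V_j\subseteq kV$, the claim follows.
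\end{proof}

By induction on $n$, we construct $g_1,\ldots,g_n\in G$ and $t_s\in K$, for $s\in\{0,1\}^n$, such that
\begin{enumerate}
\item[(i)] $g_jz_0t_s\in O_{s(j)}$ for all $j\leqslant n$ and all $s$;
\item[(ii)] $\fh\big(\bigcap_s D_{z_*}t_s^{-1}\big)>0$.
\end{enumerate}
Start with $t_\emptyset:=u$, and suppose that stage $n$ is complete. The conditions in (i) are open, and translation is continuous in $L^1(\fh)$. So there is a neighborhood $V$ of the identity with the following property: for any $v_{s,i}\in V$, the $2^{n+1}$ elements $t_{s^\frown i}:=t_sv_{s,i}$ satisfy (ii), and they satisfy (i) for $j\leqslant n$.

By \eqref{eq:L1} and (ii), the set $\bigcap_sD_zt_s^{-1}$ is nonempty for all $z$ in some open neighborhood $W$ of $z_*$. Take $z\in W$ as in the claim, and take $k\in\bigcap_sD_zt_s^{-1}$. Since $kt_s\in D_z$, we can choose $v_{s,i}\in V$ with $zkt_sv_{s,i}\in O_i$ for all $s$ and $i$. Finally, choose $g_{n+1}$ with $g_{n+1}z_0$ so close to $zk$ that $g_{n+1}z_0t_{s^\frown i}\in O_i$ for all $s$ and $i$. This completes stage $n+1$.

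By (i), any $p\in\rho^{-1}(z_0t_s)$ satisfies $g_jp\in A_{s(j)}$ for all $j\leqslant n$. So $(f\circ g_n)$ is independent, a contradiction.
\end{proof}

\subsection{Arbitrary tame minimal flows}
Let $X$ be any minimal flow below $\CA$. Choose $x_0\in uX$, and note that $uX=Kx_0$. The subgroup $H:=\{k\in K:kx_0=x_0\}$ is $\tau$-closed: if $g_i\to u$, $a_i\in H$ and $g_ia_i\to k$, then $kx_0=\lim_i g_ix_0=x_0$. Define
$$e\colon\CM\to X\times Y,\quad e(p):=(px_0,py_0),\qquad \widetilde X:=e[\CM].$$
The flow $\widetilde X$ is minimal and tame, and $e(ph)=e(p)$ for $h\in H$. Let $\eta\colon\widetilde X\to X$ be the projection. We denote the image of $\fh_y$ in $Z/H$ by $\bar\fh_y$.

\begin{lemma}\label{lem:descent}
The map $\eta$ is strongly proximal. The formula $\iota(e(p)):=\rho(p)H$ defines an irreducible factor map $\iota\colon\widetilde X\to Z/H$. If $f\in C(\widetilde X)$ and $y\in Y_{f\circ e}$, then $f$ is constant on $\bar\fh_y$-almost every fiber of $\iota$.
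\end{lemma}

\begin{proof}
By \eqref{eq:uY}, $u$ maps $\eta^{-1}(x)$ to the single point $(ux,y_0)$. By Lemma~\ref{lem:operators}(1), it sends every probability measure on this fiber to a point mass.

Suppose that $e(p)=e(q)$. As $py_0=qy_0$, there is $k\in K$ with $\rho(q)=\rho(pk)$. Applying $u$ and using injectivity of $\rho$ on $K$, we get $uq=upk$. Then $upx_0=uqx_0=upkx_0$, so $k\in H$. Thus $\iota$ is well defined, and it is continuous because $e$ is a quotient map.

Let $D\subseteq\widetilde X$ be closed with $\iota[D]=Z/H$. The closed set $e^{-1}[D]$ is $H$-invariant, so $\rho$ maps it onto $Z$. By Proposition~\ref{prop:irreducible}, $D=\widetilde X$. Finally, $\iota^{-1}(zH)=e[\rho^{-1}(z)]$, so the last assertion follows from Theorem~\ref{thm:domination}.
\end{proof}

\begin{lemma}\label{lem:unique}
Every minimal flow $X$ below $\CA$ carries exactly one probability measure fixed by $K$.
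\end{lemma}

\begin{proof}
The image of $\lambda$ under $q\mapsto qx_0$ is such a measure. Let $\mu$ be any such measure. Then $\mu':=\mu\otimes\delta_{y_0}$ is a $K$-fixed measure on $X\times Y$. It is concentrated on $\widetilde X$: since $u(X\times Y)\subseteq\widetilde X$, every continuous $F$ vanishing on $\widetilde X$ satisfies $\int F\,d\mu'=\int F\circ u\,d\mu'=0$. The measure $\iota_*\mu'$ is $K$-fixed and is concentrated on $z_0K/H\cong K/H$, where $K$ acts by left translations. So $\iota_*\mu'=\bar\fh_{y_0}$, and $\iota_*(p\mu')=\bar\fh_{py_0}$ for all $p\in\CM$.

Take $f\in C(X)$, viewed also as a function on $\widetilde X$. Let $\bar f(w)$ be the maximum of $f$ on $\iota^{-1}(w)$; this is an upper semicontinuous function of $w$. By Lemma~\ref{lem:descent},
$$\int f\,d(p\mu)=\int\bar f\,d\bar\fh_{py_0}\qquad\text{whenever }py_0\in Y_{f\circ e}.$$
The right-hand side does not depend on $\mu$. Such $p$ are dense in $\CM$, because $\rho$ is irreducible and $\sigma$ is open. By continuity in $p$, the number $\int f\,d\mu=\int f\,d(u\mu)$ does not depend on $\mu$ either.
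\end{proof}

Now let $X$ be a tame minimal flow and $\CA=E(X,G)$. For $f\in C(X)$ and $x\in X$, define $f^x\in C(\CM)$ by $f^x(q):=f(qx)$. These functions separate the points of $\CM$. Each $z\in Z$ is a contractive algebra homomorphism from $C(\CM)$ to $L^\infty(\lambda)$. By the Stone--Weierstrass theorem,
\begin{equation}\label{eq:determined}
z\text{ is determined by the values }z(f^x),\qquad f\in C(X),\ x\in X.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
The first part is Lemma~\ref{lem:descent}. Assume that $X$ is metrizable. By Lemma~\ref{lem:unique} applied to $\CM$, right multiplication by any $k\in K$ preserves $\lambda$. Given $x\in X$, write $ux=kx_0$. Then $f^x(pq)=f^{x_0}(pqk)$ for $p,q\in\CM$, so $z(f^x)$ is determined by $z(f^{x_0})$. Let $(f_n)$ be dense in $C(X)$. By \eqref{eq:determined}, the map $z\mapsto(z(f_n^{x_0}))_n$ embeds the compact space $Z$ into the metrizable space $L^2(\lambda)^{\mathbb N}$. So $Z$ is metrizable, and hence so are $K$, $Y$ and $\widetilde X$. The irreducible map $\iota$ is then almost one-to-one. For the final assertion, apply Lemma~\ref{lem:descent} to a countable family of functions separating the points of $\widetilde X$.
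\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amenable}]
Let $\mu$ be an invariant measure on $X$. It is fixed by all of $\CA$. By Lemma~\ref{lem:unique}, for every $x\in X$ it is the image of $\lambda$ under $q\mapsto qx$. Let $p\in\CM$ and $f\in C(X)$. Lemma~\ref{lem:operators}, applied to $\mu$, gives
$$f\circ(up)=U_pU_uf=U_pf=f\circ p\quad\text{in }L^2(\mu).$$
Pulling this back along $q\mapsto qx$, we get $\rho(up)(f^x)=\rho(p)(f^x)$. So $\rho(up)=\rho(p)$ by \eqref{eq:determined}, and $Y$ is trivial by \eqref{eq:uY}.

Thus $\widetilde X\cong X$, and $G$ acts on $Z/H\cong K/H$ by translations, hence equicontinuously. The map $\iota$ is injective on $uX=Kx_0$, so $u$ identifies any two points in one of its fibers. Every equicontinuous factor identifies proximal points, so $\iota$ is the maximal equicontinuous factor. The other assertions follow from Lemma~\ref{lem:descent}.
\end{proof}

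In this situation, Lemma~\ref{lem:unique} gives the unique ergodicity theorem of \cite{HK1}. Also, every $f\in C(X)$ agrees almost everywhere with a function lifted from $K/H$, which gives the isomorphism $L^\infty(X,\mu)\cong L^\infty(K/H)$ of \cite{HK}.

\section{Specializations to model-theoretic contexts}

\subsection{Definable groups}
Let $G$ be a group definable in a NIP structure $M$. Let $S_{G,\mathrm{ext}}(M)$ be the Stone space of the algebra of externally definable subsets of $G$. This is a tame ambit with a left continuous semigroup operation extending the action \cite[Subsection 6.1]{HK}. The minimal flows below it are the externally definable minimal flows of \cite{KP}. Take $\CA:=S_{G,\mathrm{ext}}(M)$.

\begin{cor}\label{cor:groups}
\begin{enumerate}
\item The Ellis group $u\CM$ is the externally definable generalized Bohr compactification of $G$.
\item Let $D\subseteq G$ be externally definable. The set of $z\in Z$ such that $\rho^{-1}(z)$ contains both a type containing $D$ and a type omitting $D$ is closed and nowhere dense. It is $\fh_y$-null for all $y$ in a dense $G_\delta$ subset of $Y$.
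\end{enumerate}
\end{cor}

\begin{proof}
Item (1) is Theorem~\ref{thm:main}. The set in (2) is the intersection of the images of two complementary clopen sets, so it is closed. It has empty interior by irreducibility. For the last assertion, apply Theorem~\ref{thm:domination} to the indicator function of one of these clopen sets.
\end{proof}

If $G$ is definably amenable, then by \cite{CPS} the ambit $\CA$ is amenable and its Bohr compactification is $\bar G/\bar G^{00}$, where $\bar G$ is the interpretation of $G$ in a monster model. So $Y$ is a point and $Z=\bar G/\bar G^{00}$, which is the setting of \cite{CS,Si}.

\subsection{First order theories}
Put $G:=\aut(\FC)$, $X:=S_{\bar c}(\FC)$, $x_0:=\tp(\bar c/\FC)$ and $E:=E(X,G)$. Following \cite{HK}, let $\fb_1\colon G\to B_1$ and $\fb_2\colon G\to B_2$ be the Bohr compactifications below the ambits $(X,x_0)$ and $E$, respectively. Let $w_2\colon E\to B_2$ be the continuous semigroup homomorphism extending $\fb_2$.

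For a small model $N\prec\FC$, enumerated by a subtuple $\bar m$ of $\bar c$, let $r_N\colon E\to S_{\bar m}(N)$ be the continuous map sending $p$ to the restriction of $px_0$. The class of $g\in G$ in the Lascar group $\gal_L(T)=G/\autf_L(\FC)$ depends only on $\tp(g(\bar m)/N)$. This defines a map $\nu_N\colon S_{\bar m}(N)\to\gal_L(T)$. The following facts hold in any theory.

\begin{fact}\label{fact:Lascar}
\begin{enumerate}
\item \textup{\cite[Section 2]{KPR}} The map $\ell:=\nu_N\circ r_N\colon E\to\gal_L(T)$ does not depend on $N$. It is a semigroup homomorphism extending the quotient map $G\to\gal_L(T)$.
\item \textup{\cite[Lemma 6.9]{HK}} $\autf_L(\FC)\leqslant\ker\fb_2$.
\item \textup{\cite[Proposition 6.13]{HK}} The compactification $\fb_1$ is the quotient map $G\to\gal_{KP}(T)$.
\end{enumerate}
\end{fact}

By (2), $\fb_2$ induces an abstract group homomorphism $\beta\colon\gal_L(T)\to B_2$. So $\Psi:=\beta\circ\ell\colon E\to B_2$ is a second semigroup homomorphism extending $\fb_2$. It factors through evaluation at $x_0$, but is not evidently continuous. We will show that $\Psi=w_2$ under NIP.

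Let $\FC'\succ\FC$ be a larger monster model. Write $\varphi^1$ for $\varphi$ and $\varphi^0$ for $\neg\varphi$.

\begin{lemma}\label{lem:dense}
Let $S\subseteq S_{\bar m}(N)$ be nonempty and closed, and let $D_0,D_1$ be dense subsets of $S$. Let $\varphi(\bar y,\bar z)$ be a formula and $\bar d$ a tuple from $\FC'$. Suppose that, for $i=0,1$, every realization in $\FC$ of a type in $D_i$ satisfies $\varphi^i(\bar y,\bar d)$. Then $\varphi$ has the independence property.
\end{lemma}

\begin{proof}
Fix $n$. The types over $N$ in variables $\bar y_1,\ldots,\bar y_n$ whose restrictions to each $\bar y_j$ lie in $S$ form a compact space, which maps continuously onto $S^n$. By Zorn's lemma and compactness, it has a minimal closed subset $J$ which still maps onto $S^n$. For $s\in\{0,1\}^n$, let $J_s$ be the closed set of types in $J$ containing the formula
$$\exists\bar z\ \bigwedge_{j\leqslant n}\varphi^{s(j)}(\bar y_j,\bar z).$$
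Every type in $J$ lying over $\prod_jD_{s(j)}$ belongs to $J_s$: realize it in $\FC$, and use $\bar d$ as a witness. So the image of $J_s$ is closed and dense in $S^n$, and $J_s=J$ by minimality. Hence any type in $J$ contains all $2^n$ of these formulas. Since $n$ was arbitrary, $\varphi$ has the independence property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theories}]
Let $\CM$ be a minimal left ideal of $E$ and $u\in\CM$ an idempotent. Then $\Psi(u)=w_2(u)=1$.

Suppose that $\delta:=w_2(p)^{-1}\Psi(p)\ne1$ for some $p\in\CM$. Choose a closed neighborhood $F_0$ of $1$ in $B_2$ which is disjoint from $F_1:=F_0\delta$. The set $O:=\CM\cap w_2^{-1}[\operatorname{int}F_0]$ is open in $\CM$ and contains $u$. By minimality, $O_0:=O\cap Gu$ and $O_1:=O\cap Gp$ are dense in $\overline O$. For $g\in G$ we have $\Psi(gu)=w_2(gu)$ and $\Psi(gp)=w_2(gp)\delta$. Therefore
$$\Psi[O_i]\subseteq F_i\qquad(i=0,1).$$

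The disjoint closed sets $w_2^{-1}[F_0^{-1}]$ and $w_2^{-1}[F_1^{-1}]$ are separated by a finite Boolean combination of sets of the form $\{q\in E:\psi(\bar x,\bar a)\in q(t)\}$, where $t\in X$ and $\bar a$ is a finite tuple from $\FC$. An element $g^{-1}$ lies in such a set exactly when $\psi(\bar x,g(\bar a))\in t$. Realize the finitely many types $t$ in $\FC'$. We obtain a formula $\varphi$ and finite tuples $\bar a$ from $\FC$ and $\bar d$ from $\FC'$ such that, for all $g\in G$ and $i=0,1$,
\begin{equation}\label{eq:separate}
\fb_2(g)\in F_i\quad\Longrightarrow\quad\FC'\models\varphi^i(g(\bar a),\bar d).
\end{equation}

Choose a small model $N$ containing $\bar a$, and add dummy variables so that $\varphi$ applies to its enumeration $\bar m$. Put $S:=r_N[\overline O]$ and $D_i:=r_N[O_i]$. Then $S$ is closed, and both $D_0$ and $D_1$ are dense in it. If $q\in O_i$, then any realization of $r_N(q)$ in $\FC$ has the form $g(\bar m)$ for some $g\in G$, and $\fb_2(g)=\Psi(q)\in F_i$. By \eqref{eq:separate} and Lemma~\ref{lem:dense}, $\varphi$ has the independence property. This contradicts NIP.

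Thus $\Psi=w_2$ on $\CM$. For arbitrary $p\in E$ we have $pu\in\CM$, so
$$\Psi(p)=\Psi(pu)=w_2(pu)=w_2(p).$$
Consequently, $w_2(p)$ depends only on $px_0$. Evaluation at $x_0$ is a quotient map from $E$ onto $X$, so $w_2$ induces a continuous map of ambits $X\to B_2$. Hence $\fb_2$ is a compactification below $X$, and so a factor of $\fb_1$. Conversely, $\fb_1$ is a factor of $\fb_2$, because $X$ is a factor of $E$. The two compactifications therefore coincide, and Fact~\ref{fact:Lascar}(3) completes the proof.
\end{proof}

We close with some comments.
\begin{itemize}
\item If $T$ is NIP and amenable, then $E$ is amenable \cite[Proposition 6.17]{HK}. Corollary~\ref{cor:GNC} and Theorem~\ref{thm:theories} then give $u\CM\cong\gal_{KP}(T)$. This derives \cite[Theorem 0.7]{KNS} from the abstract theory, as envisaged in \cite{HK}.
\item Without metrizability, ``irreducible'' cannot be replaced by ``almost one-to-one''. The minimal left ideal of the Ellis semigroup of a Sturmian flow is the circle with every point doubled, and every fiber of $\rho$ has two points.
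\item The extension $\eta$ in Theorem~\ref{thm:minimal} cannot be omitted in general \cite{Gl18}.
\item Our arguments do not describe the generalized Bohr compactification below an ambit which is not tame. In particular, we do not settle \cite[Theorem 2.5]{KP} outside NIP.
\end{itemize}

\end{document}
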